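\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title[Bounded Ricci curvature and the Ricci flow]{Nonexistence of Ricci flows under bounded Ricci curvature via pseudolocality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a two-sided bound on the Ricci curvature does not imply short-time existence of the Ricci flow. Every noncompact manifold of dimension at least four carries a complete metric whose Ricci tensor tends to zero at infinity with all its derivatives, whose sectional curvature grows as slowly as we wish, and from which no complete Ricci flow starts. We also follow certain perturbations of the Riemannian Schwarzschild metric up to their singular time, and show that the shortest lifespan of a closed Ricci flow with $|Rm|\le 1$ and $|Ric|\le\ep$ initially is of order $\log(1/\ep)$. The main tools are pseudolocality and a conformal change of the background metric.
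\end{abstract}

\maketitle

\section{Introduction}

On a closed manifold the Ricci flow can be started from any smooth metric \cite{Ham82}. On a complete noncompact manifold it can be started when the curvature tensor is bounded, by the theorem of Shi \cite{Shi}. Many authors have since replaced this bound by other hypotheses; among them are Giesen and Topping \cite{GT}, Xu \cite{Xu}, Cabezas-Rivas and Wilking \cite{CW}, Hochard \cite{Hoc}, He \cite{He1,He2}, and Bamler, Cabezas-Rivas and Wilking \cite{BCW}. The standard candidates for nonexistence contain a sequence of thinner and thinner round necks \cite{Top}, and their Ricci curvature is unbounded.

In this article we consider the question of whether Shi's theorem remains true when only the Ricci curvature is bounded. There is evidence in its favour. A Ricci bound along a closed flow prevents singularities \cite{Ses}, and it controls the full curvature locally \cite{KMW}. An initial Ricci bound gives a definite lifespan when it is combined with a lower bound of the conjugate radius on a closed manifold \cite{DWY}, or with almost Euclidean volume of small balls \cite{He1}. The flow also exists when the curvature grows at most quadratically, provided the Ricci tensor and its first two derivatives are small enough where the curvature is large \cite{He2}. To our knowledge the general question has remained open. We answer it in the negative in every dimension $n\ge4$. For $n\le 3$ the Ricci tensor determines the curvature, and Shi's theorem applies.

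By a \emph{complete Ricci flow} we mean a smooth solution on $M\times[0,T]$ whose time slices are all complete. No curvature bound is assumed. We write $S$ for the scalar curvature. A ball satisfies the \emph{$\eta$-almost Euclidean isoperimetric inequality} if $|\partial\Omega|^n\ge(1-\eta)n^n\omega_n|\Omega|^{n-1}$ for all regular domains $\Omega$ in it, where $\omega_n$ is the volume of the Euclidean unit ball. The following theorem is due to Perelman \cite{Per} for closed flows and to Chau, Tam and Yu \cite{CTY} for complete flows with bounded curvature. The curvature assumption was recently removed by Huang and Peng \cite[Theorem 1.1 and Corollary 5.1]{HP}.

\begin{thm}[Pseudolocality]\label{thm:pseudo}
For each $n$ there are $\eta_0,\sigma_0>0$ such that the following holds for any complete Ricci flow $(M^n,g(t))$, $t\in[0,T]$. If at time $0$ we have $S\ge-\ell^{-2}$ on $B(x,\ell)$, and this ball satisfies the $\eta_0$-almost Euclidean isoperimetric inequality, then
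\[|Rm|(x,t)\le \frac1t\quad\text{for}\quad 0<t\le\min\{T,\sigma_0\ell^2\}.\]
\end{thm}

The method of He \cite{He1} is to complete a bounded domain by a conformal factor that hardly changes the curvature conditions, and then to use pseudolocality to bound the lifespan from below, independently of the completion. We use the same two ingredients to bound lifespans from above. Pseudolocality shows that a suitable bounded domain forces a singularity however it is completed, and a conformal change allows us to place infinitely many such domains in one manifold.

\begin{thm}\label{thm:main}
Let $M$ be a connected noncompact manifold of dimension $n\ge4$, let $o\in M$, and let $\varphi:[0,\infty)\to[1,\infty)$ be nondecreasing and unbounded. Then $M$ carries a complete metric $g$ such that

(i) $|Ric|\le1$, and $|\nabla^jRic|(x)\to0$ as $x\to\infty$ for every $j\ge0$;

(ii) $|Rm|(x)\le\varphi(d(o,x))$ for all $x\in M$;

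(iii) there is no complete Ricci flow on $M\times[0,T]$ with $g(0)=g$, for any $T>0$.
\end{thm}

The domains are taken from an explicit family. Let $q=n-2$ and $X=\R^2\times\Sp^q$. For $0\le\ep\le\frac14$ define
\begin{equation}\label{eq:model}
g_\ep=\frac{d\rho^2}{V}+c_\ep^2V\,d\theta^2+\rho^2g_{\Sp^q},\qquad V=1-\frac{1+\ep}{\rho^{q-1}}+\frac{\ep}{\rho^{q}},
\end{equation}
where $\rho\ge1$, $\theta\in\R/2\pi\mathbb Z$ and $c_\ep=2/(q-1-\ep)$. Since $V(1)=0$ and $V'(1)=2/c_\ep$, the metric closes up smoothly along the sphere $\Sigma=\{\rho=1\}$. It is scalar-flat, and its Ricci curvature is $O(\ep)$. The metric $g_0$ is the Ricci-flat Riemannian Schwarzschild metric, and for $n=4$ the $g_\ep$ are Riemannian Reissner--Nordstr\"om metrics.

\begin{thm}\label{thm:model}
Let $0<\ep\le\frac14$, and let $g_\ep(t)$, $t\in[0,T_\ep)$, be the maximal solution with bounded curvature starting from $g_\ep$. Let $r(t)$ be the radius of $\Sigma$ at time $t$. Then

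(i) $T_\ep\le C(n)\log(1/\ep)$;

(ii) $|Rm|\le C(n)r(t)^{-2}$, and $r(t)\to0$ as $t\to T_\ep$;

(iii) as $t\to T_\ep$, the metrics $r(t)^{-2}g_\ep(t)$, based at a point of $\Sigma$, converge smoothly to the standard cylinder $\R^2\times\Sp^q$.
\end{thm}

The linear instability of $g_0$ in dimension four was discovered by Gross, Perry and Yaffe \cite{GPY}, and Takahashi \cite{Tak} constructed an ancient Ricci flow coming out of it. The collapse of $\Sigma$ in finite time was observed numerically by Headrick and Wiseman \cite{HW}, for a boundary value problem. Theorem \ref{thm:model} proves that this collapse occurs for the complete metrics $g_\ep$, and gives its time scale.

\begin{rem}
The idea of inserting small Schwarzschild pieces in a manifold while keeping the Ricci curvature bounded goes back to Anderson \cite{And}. As in his examples, our metrics are collapsed: the volumes of unit balls are not bounded from below. We do not address the question under an additional noncollapsing assumption.
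\end{rem}

The construction has two consequences for closed manifolds. The first is that no finite number of derivatives of the Ricci tensor controls the lifespan.

\begin{cor}\label{cor:closed}
Let $M$ be a closed manifold of dimension $n\ge4$. For any $\eta>0$ and $j_0\ge0$, there is a metric on $M$ with $|\nabla^jRic|\le\eta$ for all $j\le j_0$ whose Ricci flow becomes singular before time $\eta$.
\end{cor}

It was shown in \cite{He2} that the lifespan improves when the Ricci curvature is small relative to the full curvature. The second consequence is the exact order of this improvement.

\begin{cor}\label{cor:sharp}
Let $M$ be a closed manifold of dimension $n\ge4$, and let $\mathcal T(M,\ep)$ be the infimum of the lifespans of Ricci flows on $M$ with $|Rm|\le1$ and $|Ric|\le\ep$ initially. There is $C=C(n)$ such that for $0<\ep<1/C$,
\[C^{-1}\log(1/\ep)\le\mathcal T(M,\ep)\le C\log(1/\ep).\]
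\end{cor}

The result of \cite{HP} is needed only to exclude flows with unbounded curvature in Theorem \ref{thm:main}. Theorem \ref{thm:model} and the two corollaries do not depend on it.

\section{Proof of nonexistence}

In this section we assume Theorem \ref{thm:model}, which is proved in Section 3. We write $\Box=\partial_t-\Delta_{g(t)}$. From (\ref{eq:model}) and the curvature formulas in Section 3, the metrics $g_\ep$ satisfy
\begin{equation}\label{eq:bounds}
|\nabla^jRm|\le C_j\rho^{-2-j},\qquad|\nabla^jRic|\le C_j\ep,\qquad|\nabla\rho|\le1,
\end{equation}
with $C_j=C_j(n)$. At infinity $g_\ep$ is asymptotic to the flat product of $\R^{n-1}$ and a circle of radius $c_\ep$. In particular its injectivity radius is bounded from below.

We first put pseudolocality in the form that we need.

\begin{lem}\label{lem:local}
For any $n,\Lambda,v$ there are $\sigma,C>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow. Suppose that at time $0$ we have $|Rm|\le\Lambda$ on $B(x,1)$ and $Vol\,B(x,1)\ge v$. Then $|Rm|\le C$ on $B_{g(0)}(x,\frac12)$ for $t\le\min\{\sigma,T\}$. Moreover, initial bounds for the derivatives of $Rm$ on $B(x,1)$ give bounds for them on $B_{g(0)}(x,\frac14)$ during the same time interval.
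\end{lem}

\begin{proof}
By \cite{CGT} the initial injectivity radius is bounded from below on $B(x,\frac34)$. Hence Theorem \ref{thm:pseudo} applies at every point of this ball with some $\ell=\ell(n,\Lambda,v)$, and $|Rm|\le1/t$ there for a definite time. For $y\in B_{g(0)}(x,\frac12)$, the shrinking balls lemma \cite[Corollary 3.3]{ST} gives $B_{g(t)}(y,\frac18)\subset B_{g(0)}(y,\frac14)$ for a definite time. Chen's estimate \cite[Theorem 3.1]{Chen} says that a bound $|Rm|\le 1/t$ on such evolving balls, together with an initial curvature bound, implies $|Rm|(y,t)\le C$. The last statement is Shi's local estimate with initial derivative bounds \cite[Theorem 11]{LT}.
\end{proof}

\begin{lem}\label{lem:conv}
Let $(Y,h(t))$, $t\in[0,T]$, be a complete Ricci flow with bounded curvature, such that the injectivity radius of $h(0)$ is bounded from below. Let $Y_i$ be open sets exhausting $Y$. Suppose each $Y_i$ is embedded as an open set in a manifold carrying a complete Ricci flow $g_i(t)$, $t\in[0,T]$. If $g_i(0)\to h(0)$ in $C^\infty_{loc}(Y)$, then $g_i\to h$ in $C^\infty_{loc}(Y\times[0,T])$.
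\end{lem}

\begin{proof}
Choose $\Lambda$ and $v$ so that all unit balls of all the metrics $h(t)$ satisfy the hypotheses of Lemma \ref{lem:local} with room to spare. Suppose $g_i(t_1)\to h(t_1)$. On any compact set, and for large $i$, Lemma \ref{lem:local} bounds the curvature of $g_i$ and all its derivatives on $I=[t_1,\min\{t_1+\sigma,T\}]$. So every subsequence has a further subsequence converging in $C^\infty_{loc}(Y\times I)$. The limit starts from $h(t_1)$ and has $|Rm|\le C$ everywhere, hence it equals $h$ by the uniqueness theorem of Chen and Zhu \cite{CZ}. Since $\sigma$ does not depend on $t_1$, finitely many steps finish the proof.
\end{proof}

Lemma \ref{lem:conv} says nothing beyond the singular time of the limit, and the flows $g_i$ have no symmetry. The next lemma is used to show that they still become singular. It locates the region of large scalar curvature by means of a solution of the heat equation. The gradient estimate for such solutions on a Ricci flow background is used extensively in \cite{Bam}.

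\begin{lem}\label{lem:zero}
Let $B\ge1$ and $\tau=nB$. Let $g(t)$, $t\in[0,\tau]$, be a smooth Ricci flow on a compact $n$-manifold $\Omega$ with boundary. Let $u:\Omega\times[0,\tau]\to\R^2$ be smooth, with $\Box u=0$ and $1+2|\nabla u|^2\le B$. Suppose

(i) $|u|\ge2\tau$ on $\partial\Omega\times[0,\tau]$;

(ii) $S>-\frac1{4\tau}$ on $\Omega\times\{0\}$ and on $\partial\Omega\times[0,\tau]$;

(iii) at time $0$ we have $S\ge1$ wherever $|u|\le2\tau$.

\noindent Then $u(\cdot,t)$ has no zero for some $t$.
\end{lem}

\begin{proof}
For $t<\tau$ let
\[z=\tau-t+|u|^2,\qquad\mu=\frac1{2\tau-t},\qquad\Phi=\frac\tau z-\mu.\]
We have $\Box z=-1-2|\nabla u|^2\ge-B$, so $\Box z^{-1}\le Bz^{-2}$. Since $\mu'=\mu^2$ and $B=\tau/n$,
\[\Box\Phi\le\frac1n(\Phi+\mu)^2-\mu^2<\frac2n\Phi^2.\]
On the other hand $\Box S=2|Ric|^2\ge\frac2nS^2$. We have $\Phi<1$ at time $0$, and $\Phi\le-\frac1{4\tau}$ wherever $|u|\ge2\tau$. Thus $S>\Phi$ on the parabolic boundary, and the maximum principle gives $S>\Phi$ for $t<\tau$. At a zero of $u(\cdot,t)$ this implies $S>\frac{\tau}{\tau-t}-\frac1\tau$. As $S$ is bounded on $\Omega\times[0,\tau]$, there is no zero when $t$ is close to $\tau$.
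\end{proof}

By uniqueness \cite{CZ}, the solution $g_\ep(t)$ is invariant under $O(2)\times O(q+1)$. Hence
\begin{equation}\label{eq:ansatz}
g_\ep(t)=ds^2+a^2d\theta^2+b^2g_{\Sp^q},
\end{equation}
where $s$ is the distance from $\Sigma$ at time $t$. We will see in Lemma \ref{lem:signs} that $0\le a_s\le1$ and $S\ge0$. In Theorem \ref{thm:model}(iii) the rescaled functions $a$ converge to $s$, and the limit has scalar curvature $q(q-1)\ge2$. Since $a$ is nondecreasing in $s$, for every $K$ we have
\begin{equation}\label{eq:cyl}
S>r(t)^{-2}\quad\text{on}\quad\{a\le Kr(t)\}\quad\text{when $t$ is close to $T_\ep$.}
\end{equation}
We can now prove the upper bound for the lifespan.

\begin{lem}\label{lem:lifespan}
For each $\ep\in(0,\frac14]$ there is $L(\ep)$ with the following property. If a Riemannian $n$-manifold contains an open set isometric to $(\{\rho<L(\ep)\},g_\ep)$, then it is not the initial data of a complete Ricci flow on $[0,T_\ep+1]$.
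\end{lem}

\begin{proof}
Suppose not. Then there are complete flows $g_i(t)$, $t\in[0,T_\ep+1]$, on manifolds containing $\{\rho<i\}$, with $g_i(0)=g_\ep$ on this set. By Lemma \ref{lem:conv}, $g_i\to g_\ep$ in $C^\infty_{loc}(X\times[0,T_\ep))$.

Fix $t_0<T_\ep$, to be chosen at the end, and define the smooth map
\[u_0=a(\cdot,t_0)(\cos\theta,\sin\theta):X\to\R^2.\]
With respect to $g_\ep(t_0)$ we have $|\nabla u_0|^2=a_s^2+1\le2$. Apply Lemma \ref{lem:conv} to the flow $g_\ep(t)$ itself, with base points going to infinity and with the static flat limit. It shows that $g_\ep(t_0)-g_\ep(0)$ tends to zero at infinity with all derivatives. In particular $a(\cdot,t_0)$ increases to $c_\ep$.

Take $\rho_1$ large depending on $t_0$, and then take $i$ large. Let $\Omega=\{\rho\le\rho_1\}$. On unit balls centered on $\partial\Omega$, the metric $g_i(t_0)$ and the map $u_0$ are as close as we wish, in any fixed $C^k$ norm, to the flat metric and to $c_\ep(\cos\theta,\sin\theta)$. Solve $\Box u=0$ with respect to $g_i(t)$ on $\{\rho\le\rho_1+2\}\times[t_0,t_0+1]$, with $u=u_0$ on the parabolic boundary. Then $|u|\le c_\ep$. By Lemma \ref{lem:local} and the local Schauder estimates up to the initial time, there are $\sigma\in(0,1)$ and $C_1\ge2$, \emph{independent of $t_0$}, such that
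\[|S|+|\nabla u|+|\partial_tu|\le C_1\quad\text{on}\quad\partial\Omega\times[t_0,t_0+\sigma].\]
After decreasing $\sigma$, we also have $|u|\ge c_\ep/2$ there. Since $\Box|\nabla u|^2=-2|\nabla^2u|^2$, the maximum principle gives $|\nabla u|\le C_1$ on $\Omega\times[t_0,t_0+\sigma]$.

Consider the disk $\Omega\cap(\R^2\times\{y\})$ for some $y\in\Sp^q$. On its boundary, $u(\cdot,t_0)$ has winding number one, and $u$ does not vanish there up to time $t_0+\sigma$. Therefore $u(\cdot,t)$ has a zero in $\Omega$ for every $t\in[t_0,t_0+\sigma]$.

Let $B=1+2C_1^2$ and $\tau=nB$. These numbers do not depend on $t_0$. So we may choose $t_0$ such that (\ref{eq:cyl}) holds with $K=2\tau$, and such that $r=r(t_0)$ satisfies
\[\tau r^2\le\sigma,\qquad2\tau r\le c_\ep/2,\qquad C_1r^2<\frac1{4\tau}.\]
Recall that $g_\ep(t_0)$ has $S\ge0$. For large $i$, the flow $r^{-2}g_i(t_0+r^2t)$ and the map $r^{-1}u(\cdot,t_0+r^2t)$ then satisfy all the hypotheses of Lemma \ref{lem:zero} on $\Omega\times[0,\tau]$. This contradicts the existence of a zero at every time.
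\end{proof}

The other ingredient is the conformal change. As in \cite{He1}, the factor is constant on the domains that we want to keep, and it makes an exhaustion function Lipschitz. That a conformal change can produce a complete metric with bounded curvature was first shown by Greene \cite{Gre}.

\begin{lem}\label{lem:conformal}
Let $\{U_k\}$ be a locally finite family of disjoint embedded copies of $D^2\times\Sp^q$ in a connected $n$-manifold $M$, where $D^2$ is the closed disk. Let $\ep_k\in(0,\frac14]$, $m_k>0$, $L_k\ge3$, $\eta>0$ and $j_0\ge0$. Then there is a complete metric on $M$ with the following properties, where $C_j=C_j(n)$:

(i) each $U_k$ contains an isometric copy $P_k$ of $(\{\rho\le L_k\},m_k^2g_{\ep_k})$;

(ii) $|\nabla^jRm|\le C_j(m_kL_k)^{-2-j}$ on $U_k\setminus P_k$;

(iii) outside $\bigcup U_k$ we have $|\nabla^jRm|\le\eta$ for $j\le j_0$, and $|\nabla^jRm|$ tends to zero at infinity for every $j$.
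\end{lem}

\begin{proof}
We first give $g_\ep$ a conical end. Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $L\ge3$ let $\chi=\chi_0(\log\rho/\log L)$, and define
\[g_{\ep,L}=V^{\chi-1}d\rho^2+(c_\ep^2V)^{1-\chi}\rho^{2\chi}\,d\theta^2+\rho^2g_{\Sp^q}.\]
This metric equals $g_\ep$ for $\rho\le L$. For $\rho\ge L^2$ it equals the cone
\[g_C=d\rho^2+\rho^2(d\theta^2+g_{\Sp^q}).\]
On $\{\rho\ge L\}$ the coefficient of $d\rho^2$ is bounded above and below, and the logarithms of all three coefficients have uniformly bounded derivatives of each positive order with respect to $\log\rho$. The curvature formulas (\ref{eq:curv}) then give $|\nabla^jRm|\le C_j\rho^{-2-j}$ there.

Choose a metric $\bar g$ on $M$ which on a boundary collar of each $U_k$ equals $(\{1\le\rho\le2\},g_C)$, with $\partial U_k=\{\rho=2\}$ and with the given product structure. Choose a locally finite partition of unity $\{\psi_l\}$ by compactly supported functions, each of which is constant on each $U_k$. Let
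\[\gamma=\sum_l l\,\psi_l,\qquad w=\sum_l\lambda_l\psi_l,\qquad h=w^{-2}\bar g,\]
where $\lambda_l>0$. The function $\gamma$ is proper, and $|\nabla\gamma|_h=w|\nabla\gamma|_{\bar g}$. In an orthonormal frame, the curvature of $h$ has the form $w^2Rm_{\bar g}+w*\bar\nabla^2w+\bar\nabla w*\bar\nabla w$, and its covariant derivative acts on components as $w\bar\nabla+\bar\nabla w\,*$. Hence
\[|\nabla_h^jRm_h|_h\le A_j\Big(\sum_{i\le j+2}|\bar\nabla^iw|_{\bar g}\Big)^{j+2},\]
where the locally bounded function $A_j$ depends only on $\bar g$. Cover $M$ by a locally finite family of compact sets. Each of them meets finitely many supports, and each support meets finitely many of them. So by taking the $\lambda_l$ small we can make any prescribed finite number of derivatives of $w$ as small as we wish on each of these sets, simultaneously. In this way we arrange that $h$ satisfies (iii), that $|\nabla\gamma|_h\le1$, and that the constant value $\Lambda_k$ of $w^{-1}$ on $U_k$ is at least $m_kL_k^2$.

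Now replace $(U_k,h)$ by $(\{\rho\le2\Lambda_k/m_k\},m_k^2g_{\ep_k,L_k})$. The boundary collars of the two pieces are isometric by a dilation of the cone, and this identification extends to a diffeomorphism of $D^2\times\Sp^q$. We obtain a smooth metric on $M$ satisfying (i)--(iii). Since $\gamma$ is constant on each $U_k$, it is still $1$-Lipschitz, so the metric is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a locally finite family of disjoint closed balls in $M\setminus\{o\}$, indexed by $k\ge k_0$. In the $k$-th ball let $U_k$ be a tubular neighborhood of a standard sphere $\Sp^{n-2}$. Set
\[\ep_k=e^{-k},\qquad m_k=1/k.\]
With $C_0$ from (\ref{eq:bounds}), choose $L_k\ge\max\{L(\ep_k),k^2\}$ so large that $\varphi(m_kL_k/2)\ge C_0k^2$. Let $g$ be the metric from Lemma \ref{lem:conformal}, with $j_0=0$ and with $\eta$ so small that $|Rm|$ and $|Ric|$ are at most $1$ outside $\bigcup U_k$.

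On $P_k$ we have $|\nabla^jRic|\le C_jk^{j+2}e^{-k}$. On the rest of $U_k$, and on the part of $P_k$ where $\rho\ge L_k/2$, we have $|\nabla^jRm|\le C_j'k^{-2-j}$. This proves (i) when $k_0$ is large. It also shows that $|Rm|\le1$ except at the points of some $P_k$ with $\rho\le L_k/2$. At such a point $|Rm|\le C_0k^2$, while the distance from $o$ is at least $m_kL_k/2$. This proves (ii).

Suppose $g(t)$, $t\in[0,T]$, is a complete Ricci flow with $g(0)=g$. Applying Lemma \ref{lem:lifespan} to $m_k^{-2}g(m_k^2t)$ and using Theorem \ref{thm:model}(i), we get
\[T<m_k^2(T_{\ep_k}+1)\le\frac{C(n)k+1}{k^2}\]
for every $k\ge k_0$. This is impossible for $T>0$.
\end{proof}

\section{Long-time analysis of the model solutions}

In this section we prove Theorem \ref{thm:model}. The method is to find curvature inequalities preserved by the flow, in the spirit of \cite{AK,App}; other inequalities for the same symmetry group appear in \cite{BBLL}. Constants depend only on $n$ unless we say otherwise.

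For a metric of the form (\ref{eq:ansatz}), let $\alpha=a_s/a$ and $\beta=b_s/b$. We use the indices $0,1,2$ for the radial direction, the circle and the sphere. The curvature operator is diagonal, with sectional curvatures
\begin{equation}\label{eq:curv}
K_{01}=-\alpha_s-\alpha^2,\quad K_{02}=-\beta_s-\beta^2,\quad K_{12}=-\alpha\beta,\quad K_{22}=b^{-2}-\beta^2.
\end{equation}
The eigenvalues of the Ricci tensor are
\[R_0=K_{01}+qK_{02},\quad R_1=K_{01}+qK_{12},\quad R_2=K_{02}+K_{12}+(q-1)K_{22}.\]
The quantities that we will control are
\[D=R_0-R_1,\qquad E=R_2-R_0,\qquad N=\alpha\beta-\alpha_s,\]
together with
\[\zeta=\beta/a,\qquad\hat D=D/a^2,\qquad\hat N=a^2N=a_s^2+a^2(K_{01}-K_{12}).\]
Since $a$ is odd in $s$ with $a_s=1$ at $s=0$, and $b$ is even, the last three functions are smooth across $\Sigma$, and $\hat N=1$ on $\Sigma$. The following identities are immediate from (\ref{eq:curv}):
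\begin{equation}\label{eq:ident}
\begin{gathered}
D=q(K_{02}-K_{12})=-\frac{qa}{b}(b\zeta)_s,\qquad nR_2=S+D+2E,\\
(b^{q+1}K_{22})_s=b^qb_s(R_2+D/q).
\end{gathered}
\end{equation}

We now compute the evolution equations, with time derivatives taken at fixed points of $X$. On invariant functions $\Delta=\partial_s^2+(\alpha+q\beta)\partial_s$, and $[\partial_t,\partial_s]=R_0\partial_s$. From $a_t=-R_1a$ and $b_t=-R_2b$ we get
\begin{equation}\label{eq:logs}
\Box\log a=0,\qquad\Box\log b=-(q-1)b^{-2}.
\end{equation}
For any invariant function $f$ and any constant $m$ we have, away from $\Sigma$,
\begin{equation}\label{eq:rules}
\begin{aligned}
\Box(f_s)&=(\Box f)_s-(\alpha^2+q\beta^2)f_s,\\
\Box(a^{-m}f)&=2m\alpha(a^{-m}f)_s+m^2\alpha^2a^{-m}f+a^{-m}\Box f.
\end{aligned}
\end{equation}
Applying these rules to (\ref{eq:logs}) gives
\begin{align}
\Box a_s&=-2\alpha(a_s)_s-q\beta^2a_s,\label{eq:as}\\
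\Box\zeta&=2\alpha\zeta_s+\big(2(q-1)b^{-2}-q\beta^2\big)\zeta.\label{eq:zeta}
\end{align}

Both $Ric$ and $\nabla^2\log a$ solve the Lichnerowicz heat equation, the latter because $\Box\log a=0$. In the evolving orthonormal frame this equation reads $\partial_tk_{ij}=\Delta k_{ij}+2R_{iljm}k_{lm}$. For an invariant tensor with eigenvalues $k_0,k_1,k_2$, the rough Laplacian has eigenvalues
\[\Delta k_0-2\alpha^2(k_0-k_1)+2q\beta^2(k_2-k_0),\quad\Delta k_1+2\alpha^2(k_0-k_1),\quad\Delta k_2-2\beta^2(k_2-k_0).\]
Using (\ref{eq:curv}), the equation becomes
\begin{align*}
\Box k_0&=2R_0k_0+2\alpha_s(k_0-k_1)-2q\beta_s(k_2-k_0),\\
\Box k_1&=2R_1k_1-2\alpha_s(k_0-k_1)-2q\alpha\beta(k_2-k_1),\\
\Box k_2&=2R_2k_2+2\beta_s(k_2-k_0)+2\alpha\beta(k_2-k_1).
\end{align*}
Take $k_i=R_i$, and then take $(k_0,k_1,k_2)=(\alpha_s,\alpha^2,\alpha\beta)$, the eigenvalues of $\nabla^2\log a$, for which $k_2-k_0=N$. We obtain
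\begin{align*}
\Box D&=(2R_0+2R_1+4\alpha_s+2q\alpha\beta)D+2q(\alpha\beta-\beta_s)E,\\
\Box E&=(2R_0+2R_2+2(q+1)\beta_s+2\alpha\beta)E+2ND,\\
\Box N&=(2R_0+2(q+1)\beta_s+4\alpha\beta-2\alpha^2-2N)N+2\alpha\beta E.
\end{align*}
Finally we substitute (\ref{eq:curv}) and $q(\alpha\beta-\beta_s)=q\beta^2+D$, and apply (\ref{eq:rules}) with $m=\pm2$:
\begin{align}
\Box\hat D&=4\alpha\hat D_s+2(R_2-K_{01})\hat D+2q\zeta^2E,\label{eq:D}\\
\Box E&=WE+2\hat N\hat D,\label{eq:E}\\
\Box\hat N&=-4\alpha\hat N_s-2\big(K_{02}+K_{12}+(q+1)\beta^2\big)\hat N+2a^2a_s\zeta E,\label{eq:N}
\end{align}
where
\[W=2K_{01}+2(q-1)K_{22}-2(q+1)\beta^2.\]
The useful feature of this system is that all the coupling terms have a positive sign.

\begin{lem}\label{lem:signs}
Along $g_\ep(t)$ we have $0\le a_s\le1$, and the functions $\zeta,\hat D,E,\hat N,S,R_2$ are nonnegative.
\end{lem}

\begin{proof}
At time $0$ we have $b=\rho$, $b_s=\sqrt V$, $a=c_\ep b_s$ and $a_s=V'(\rho)/V'(1)$. Moreover
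\[K_{01}=-\frac{V''}2,\qquad K_{02}=K_{12}=-\frac{V'}{2\rho},\qquad K_{22}=\frac{1-V}{\rho^2}.\]
For $\ep\le\frac14$ one checks that $V'>0$ and $V''<0$ on $[1,\infty)$. This gives the inequalities for $a_s$, $\zeta$ and $\hat N$. Also
\begin{equation}\label{eq:initial}
R_0=R_1=-\frac q2\ep\rho^{-n},\qquad R_2=\ep\rho^{-n},\qquad D=S=0,\qquad E=\frac n2\ep\rho^{-n}.
\end{equation}

Fix $T'<T_\ep$. In the rest of this proof constants may depend on $\ep$ and $T'$. On $[0,T']$ the curvature is bounded and the metrics are uniformly equivalent. Hence $a$ is bounded, $a$ is bounded from below outside a neighborhood of $\Sigma$, and $b$ is proper and bounded from below. Since $\beta^2=b^{-2}-K_{22}$, the function $\beta$ is bounded. The function $a_s$ is bounded by interpolation between $a$ and $a_{ss}=-K_{01}a$. So $\zeta,\hat D,E,\hat N$ and all the zeroth order coefficients in (\ref{eq:as})--(\ref{eq:N}) are bounded.

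\emph{Claim.} Let $f_1,\dots,f_k$ be bounded smooth invariant functions, nonnegative at time $0$. Suppose that
\[\Box f_i\ge m_i\alpha(f_i)_s-C\sum_j(f_j)_-\]
at the points off $\Sigma$ where $f_i<0$. Suppose also that for each $i$, either $m_i\ge0$ or $f_i\ge0$ on $\Sigma$. Then all $f_i\ge0$ on $[0,T']$.

\emph{Proof of Claim.} Let $\omega=\log b+C'\ge1$. It is proper, and $\Box\omega$ and $\alpha\omega_s=-K_{12}$ are bounded. Let $F_i=f_i+\kappa e^{At}\omega$ with $\kappa>0$. Suppose some $F_i$ vanishes, and consider a zero at the first time this happens for any $i$. At this point $f_i<0$, and $(f_j)_-\le\kappa e^{At}\omega$ for all $j$. If $A$ is large, independently of $\kappa$, it follows that $\Box F_i-m_i\alpha(F_i)_s>0$ there. On $\Sigma$ this holds by continuity, with $\alpha(F_i)_s$ read as $(F_i)_{ss}$. But at such a zero $\Box F_i\le0$. Off $\Sigma$ we have $(F_i)_s=0$, and on $\Sigma$ we have $(F_i)_{ss}\ge0$ and $m_i\ge0$. This is a contradiction, and the claim follows by letting $\kappa\to0$.

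Apply the claim to $a_s$ and to $\zeta$, then to $1-a_s$, and then to the triple $(\hat D,E,\hat N)$. In the last step we use $\hat N\hat D\ge-C(\hat N_-+\hat D_-)$, and $\hat N=1$ on $\Sigma$. The inequality $S\ge0$ is the claim applied to $\Box S\ge0$, and $R_2\ge0$ follows from (\ref{eq:ident}).
\end{proof}

In particular $b$ is nondecreasing in $s$ and nonincreasing in $t$, so $b\ge r(t)$ and $r(t)\le1$. Define the scale invariant quantity
\[\delta(t)=r(t)^2R_2|_\Sigma=q-1-2r(t)^2\zeta|_\Sigma.\]
Here we used that $K_{02}=K_{12}=-\zeta$ on $\Sigma$.

\begin{lem}\label{lem:concave}
We have
\begin{equation}\label{eq:delta}
(r^2)'=-2\delta,\qquad\delta'=\frac8qr^2\hat D|_\Sigma.
\end{equation}
Hence $r^2$ is concave, $\ep\le\delta\le q-1$, and $T_\ep\le\frac1{2\ep}$.
\end{lem}

\begin{proof}
The first formula is $b_t=-R_2b$. On $\Sigma$, equation (\ref{eq:zeta}) reads $\zeta_t=4\zeta_{ss}+2(q-1)r^{-2}\zeta$. Together with $(r^2)'=4r^2\zeta-2(q-1)$ this gives
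\[(r^2\zeta)'=4r^2(\zeta_{ss}+\zeta^2).\]
By (\ref{eq:ident}) we have $D=-qa(\zeta_s+a\zeta^2)$, so $\hat D=-q(\zeta_{ss}+\zeta^2)$ on $\Sigma$. This proves the second formula. The rest follows from Lemma \ref{lem:signs} and $\delta(0)=\ep$.
\end{proof}

\begin{lem}\label{lem:curvature}
We have $|\nabla^jRm|\le C_jr(t)^{-2-j}$ for all $j\ge0$.
\end{lem}

\begin{proof}
By (\ref{eq:ident}) the function $b^{q+1}K_{22}$ is nondecreasing in $s$, and it is positive on $\Sigma$. Thus $0\le K_{22}\le r^{-2}$ and $0\le b_s\le1$. By (\ref{eq:ident}) again, $b\zeta$ is nonincreasing in $s$, so
\[0\le-K_{12}=a_s\zeta\le\zeta|_\Sigma\le\frac{q-1}{2r^2}.\]
From $D\ge0$ we get $K_{02}\ge-Cr^{-2}$. The inequalities $E\ge0$ and $S\ge0$ bound $K_{01}$ from above and from below by multiples of $|K_{02}|+r^{-2}$. Therefore
\[|Rm|\le C\big((K_{02})_++r^{-2}\big).\]

Fix $t_1<T_\ep$, and let $\Lambda=1+\sup_{X\times[0,t_1]}|Rm|$ and $r_1=r(t_1)$. By (\ref{eq:bounds}) and Shi's estimates with initial derivative bounds,
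\[|\nabla^jRm|\le C_j\Lambda^{1+j/2}\quad\text{on}\quad[0,t_1].\]
Suppose $K_{02}=\kappa>0$ at some point at a time $t\le t_1$. The frame is parallel along radial geodesics, so $K_{02}\ge\kappa/2$ on an outward radial segment of length $\kappa\Lambda^{-3/2}/C$. Since $b_{ss}=-K_{02}b$, the function $b_s$ decreases along it by at least $r_1\kappa^2\Lambda^{-3/2}/C$. As $0\le b_s\le1$, we get $\kappa\le C\Lambda^{3/4}r_1^{-1/2}$. Hence
\[\Lambda\le C\big(\Lambda^{3/4}r_1^{-1/2}+r_1^{-2}\big),\]
which implies $\Lambda\le Cr_1^{-2}$.
\end{proof}

Lemma \ref{lem:curvature} allows us to take limits. Given $\ep_i$ and $t_i<T_{\ep_i}$, let $r_i$ be the radius of $\Sigma$ for $g_{\ep_i}(t_i)$. Consider the flows $r_i^{-2}g_{\ep_i}(t_i+r_i^2t)$ on an interval $I=[-1,0]$ or $I=(-\infty,0]$ that their domains eventually contain or exhaust. Write them in the normal exponential coordinates of $\Sigma$ at $t=0$. The curvature and all its derivatives are uniformly bounded, and $a,b$ are nondecreasing in $s$, so the metrics do not degenerate in these coordinates. Hence a subsequence converges in $C^\infty_{loc}(X\times I)$ to a complete flow of the form (\ref{eq:ansatz}). We call it a \emph{limit flow}. It satisfies the inequalities of Lemmas \ref{lem:signs} and \ref{lem:curvature}, as well as (\ref{eq:delta}).

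\begin{lem}\label{lem:rigid}
Suppose $\delta$ is constant on a limit flow. Then either $\delta=0$ and the flow is the static metric $g_0$, or $\delta=q-1$ and $b$ is constant in space.
\end{lem}

\begin{proof}
By (\ref{eq:delta}), $\hat D$ vanishes on $\Sigma$ at all times. On invariant functions, $\Delta+4\alpha\partial_s$ is the Laplacian of the smooth metric $ds^2+a^2g_{\Sp^5}+b^2g_{\Sp^q}$ on $\R^6\times\Sp^q$. So the strong maximum principle applies to (\ref{eq:D}). It gives $\hat D\equiv0$, and then $\zeta^2E\equiv0$. By (\ref{eq:ident}), $b\zeta$ is constant in space, equal to $(q-1-\delta)/(2r)$.

If $\delta=q-1$, then $b_s\equiv0$. Otherwise $\zeta>0$, so $E\equiv0$, and each time slice is Einstein with $Ric=\delta r^{-2}g$. Since $X$ is noncompact, Myers' theorem gives $\delta=0$, and so $r\equiv1$. The last identity in (\ref{eq:ident}) now yields $b_s^2=1-b^{1-q}$, and $a=b_s/(b\zeta)=\frac2{q-1}b_s$. This is the metric $g_0$.
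\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Since $T_\ep$ is finite, the curvature is unbounded as $t\to T_\ep$. Thus (ii) follows from Lemma \ref{lem:curvature}.

To prove (iii), let $t_i\to T_\ep$ and take a limit flow on $(-\infty,0]$. On it $\delta$ is identically equal to $\lim_{t\to T_\ep}\delta(t)\ge\ep$. By Lemma \ref{lem:rigid}, it is the product of a shrinking sphere $\Sp^q$ and a complete ancient Ricci flow on $\R^2$. By Lemma \ref{lem:curvature} the curvature is at most $C/(1+|t|)$. A complete ancient flow on a noncompact surface with such a bound is flat, by a theorem of Hamilton \cite[Theorem 26.1]{Ham95}. So at $t=0$ the limit has $a=s$ and $b=1$, whichever sequence we chose. This proves (iii).

For (i) we construct a barrier for $E$. Let $\psi=b^{-q-1}-\kappa$ with $0<\kappa<\frac12$. By (\ref{eq:logs}), on any flow of the form (\ref{eq:ansatz}),
\begin{equation}\label{eq:psi}
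W\psi-\Box\psi=\big(W+(q+1)^2\beta^2-(q^2-1)b^{-2}\big)b^{-q-1}-\kappa W.
\end{equation}
For the metric $g_0$ we have $\beta^2=b^{-2}-b^{-q-1}$ and
\[W=q(q+3)b^{-q-1}-2(q+1)b^{-2},\]
so the right side of (\ref{eq:psi}) equals $(q-1)b^{-2q-2}-\kappa W$. Since $q\ge2$, we have $W\le0$ outside a compact set. Hence we can fix $\kappa=\kappa(n)$ so small that this expression is positive everywhere. It is then at least $3\lambda$ on the compact set $\{\psi\ge0\}$, for some $\lambda=\lambda(n)>0$.

Suppose (i) is false. Then there are $\ep_i$ with $T_{\ep_i}/\log(1/\ep_i)\to\infty$, and $\ep_i\to0$ by Lemma \ref{lem:concave}. Let $\tau_i=2\lambda^{-1}\log(1/\ep_i)$. Since $r^2$ is concave and positive on $[0,T_{\ep_i})$, we have $2\delta(t)\le1/(T_{\ep_i}-t)$. Thus on $[0,\tau_i+1]$,
\[\delta\to0\qquad\text{and}\qquad0\le1-r^2\le\frac{\tau_i+1}{T_{\ep_i}-\tau_i-1}\to0\]
uniformly. Given any times $t_i'\in[0,\tau_i]$, take a limit flow on $[-1,0]$ with $t_i=t_i'+1$. It has $\delta\equiv0$, so by Lemma \ref{lem:rigid} the metrics $g_{\ep_i}(t_i')$ subconverge smoothly to $g_0$. Because $b$ is monotone in $s$ and proper in the limit, the sets $\{\psi\ge0\}$ stay within a bounded distance from $\Sigma$. It follows from (\ref{eq:psi}) that for large $i$,
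\[W\psi-\Box\psi\ge2\lambda\ge\lambda\psi\quad\text{wherever $\psi\ge0$ and $t\le\tau_i$.}\]

Thus $e^{\lambda t}\psi$ is a subsolution of $\Box f=Wf$ on the compact region $\{\psi\ge0,\ t\le\tau_i\}$, and it vanishes on the lateral boundary. By (\ref{eq:E}) and Lemma \ref{lem:signs}, $E$ is a nonnegative supersolution. By (\ref{eq:initial}), at time $0$ we have $E\ge c\,\ep_i\psi$ for some $c=c(n)>0$. The maximum principle gives
\[E|_\Sigma(\tau_i)\ge\frac c2\ep_ie^{\lambda\tau_i}=\frac c{2\ep_i}\to\infty.\]
This contradicts Lemma \ref{lem:curvature}, since $r(\tau_i)\to1$.
\end{proof}

\section{Applications}

We now prove the two statements about closed manifolds, which we repeat here. In both proofs $U\subset M$ is a tubular neighborhood of a standard sphere $\Sp^{n-2}$ in a coordinate ball.

\begin{cor}
Let $M$ be a closed manifold of dimension $n\ge4$. For any $\eta>0$ and $j_0\ge0$, there is a metric on $M$ with $|\nabla^jRic|\le\eta$ for all $j\le j_0$ whose Ricci flow becomes singular before time $\eta$.
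\end{cor}

\begin{proof}
Apply Lemma \ref{lem:conformal} to the single domain $U$, with $\ep=e^{-k}$, $m=1/k$ and $L\ge\max\{L(\ep),k^2\}$, and with a small bound in (iii). As in the proof of Theorem \ref{thm:main}, on $U$ we have
\[|\nabla^jRic|\le C_j(k^{j+2}e^{-k}+k^{-2-j}),\]
and the lifespan is at most $(Ck+1)/k^2$. It remains to take $k$ large.
\end{proof}

The lower bound in the next corollary is an estimate of the kind proved in \cite{He2}, and we include a short proof. The new part is the upper bound.

\begin{cor}
Let $M$ be a closed manifold of dimension $n\ge4$. There is $C=C(n)$ such that for $0<\ep<1/C$,
\[C^{-1}\log(1/\ep)\le\mathcal T(M,\ep)\le C\log(1/\ep).\]
\end{cor}

\begin{proof}
By (\ref{eq:bounds}) we can fix $m=m(n)$ so that $m^2g_\ep$ has $|Rm|\le1$ and $|Ric|\le\ep$. Apply Lemma \ref{lem:conformal} to $U$ with this $m$, with $L\ge L(\ep)$ large and with $\eta$ small. The resulting metric satisfies the same two bounds on all of $M$. By Lemma \ref{lem:lifespan} and Theorem \ref{thm:model}, its lifespan is at most $m^2(T_\ep+1)\le C\log(1/\ep)$.

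Conversely, suppose that $|Rm|\le1$ and $|Ric|\le\ep$ initially and that the lifespan is finite. Let $t_*$ be the first time at which $\max|Rm|=3$. By the doubling time estimate, $|Rm|\le2$ on $[0,t_1]$ for some $t_1=t_1(n)>0$. On $[0,t_*]$ we have $\Box|Ric|^2\le C|Ric|^2$, so $|Ric|\le\ep e^{Ct}$. On $[t_1,t_*]$, Shi's estimates give $|\nabla^4Ric|\le C$.

Apply the interpolation inequality $\|f''\|_\infty^2\le C\|f\|_\infty\|f''''\|_\infty$ on $\R$ to the components of $Ric$ in a parallel frame along each geodesic. This controls the part of $\nabla^2Ric$ which is symmetric in the two derivatives, and the remaining part has the form $Rm*Ric$. Hence on $[t_1,t_*]$,
\[\big|\partial_t|Rm|^2\big|\le C\big(|\nabla^2Ric|+|Ric|\big)\le C\sqrt\ep\,e^{Ct}.\]
Integrating from $t_1$ to $t_*$ gives $1\le C\sqrt\ep\,e^{Ct_*}$. Therefore $t_*\ge C^{-1}\log(1/\ep)$ when $\ep$ is small.
\end{proof}

\end{document}
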